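\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\bk}{\bar k}
\newcommand{\La}{\Lambda}
\newcommand{\tk}{\tilde k}
\newcommand{\tL}{\tilde\Lambda}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\so}{{\rm I}}
\newcommand{\st}{{\rm II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\title{The Gaudin--Yang Fermi Gas at Arbitrary Repulsion.\\
Scaling Limit of Charge Fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

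\begin{document}
\maketitle

\begin{abstract}
We consider the ground state of spin-$1/2$ fermions on a ring with repulsive $\delta$-interaction. For every coupling and every density we prove that the long-wave modes of the charge density converge, together with their real-time dynamics, to a free massless boson. Its velocity and Luttinger parameter are the ones predicted by the Bethe ansatz. In the limit the charge density is independent of the spin density. We also prove the Landau criterion for this gas, uniformly in the volume.
\end{abstract}

\section{Introduction}

The nested Bethe ansatz was invented by Gaudin and Yang \cite{Gau67,Yan67} to diagonalize the Hamiltonian
\begin{gather}\label{Ham}
H=-\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}+2c\sum_{j<l}\delta(x_j-x_l),\qquad c>0,
\end{gather}
of $N$ spin-$1/2$ fermions on a ring of length $L$. According to the Luttinger liquid conjecture \cite{Hal81}, the long-wave fluctuations of charge in the ground state form a free boson field that is decoupled from the spin. The parameters of this field were deduced from finite-size corrections to the spectrum, assuming the field-theoretic description (see \cite{FK90,Sch90} and the review \cite{GBL13}). The separation of spin and charge has been observed in cold atomic gases \cite{Sen22}.

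Rigorous results are more restricted. The Luttinger model, which has linear dispersion, was solved in \cite{ML65}. For $c=\infty$ correlation functions have determinant representations \cite{IP98}. The closest result for fermions with spin is that of Benfatto, Falco and Mastropietro \cite{BFM14}, who established the Luttinger liquid structure of Hubbard-type chains at sufficiently \emph{weak} repulsion. Gaussian limits at strong coupling have recently been proved for the six-vertex model \cite{DKLM26,OAI26}, which has one component. Large-volume asymptotics of form factors were studied in \cite{Sla90,KKMST09} in rank one and in \cite{KR16} for nested models, but the passage to correlation functions in this approach involves assumptions on the form factor series. To our knowledge, the charge field of \eqref{Ham} has not been identified for any $0<c<\infty$.

In this paper we do this for all $c>0$. The main point is that the form factor series does not have to be summed. The density mode with momentum $p=2\pi n/L$ satisfies the $f$-sum rule \cite{Fey54}
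\begin{gather}\label{fsum}
\sum_\psi(E_\psi-E_0)\,\Bigl|\Bigl\langle\psi,\sum_{j}e^{ipx_j}\Omega\Bigr\rangle\Bigr|^2=Np^2 ,
\end{gather}
where $\Omega$ is the ground state and $\psi$ runs over an orthonormal eigenbasis. All terms are non-negative. We compute $n$ of them and find that they exhaust the right-hand side. A separate lower bound on excitation energies then shows that all other states are negligible.

Form factors of a local density are derivatives of scalar products with respect to a twist. This relation comes from the method of composite models \cite{IK84}, and for the nested Bethe ansatz it was obtained in \cite{PRS15}. In the gas the twist is a Galilean boost, and the scalar product is given by the $\mathfrak{gl}(2|1)$ determinant of \cite{HLPRS17}.

Section~\ref{S-M} describes the model, and Section~\ref{S-MR} states the theorems. The Bethe states that we need are constructed in Section~\ref{S-OS}. The Landau criterion is proved in Section~\ref{S-L}. Form factors are computed in Section~\ref{S-FF}, and the scaling limit is taken in Section~\ref{S-SL}.

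\section{Gaudin--Yang model}\label{S-M}

\subsection{Notation}

By scaling we set $c=1$ and fix an arbitrary density $\varrho>0$. We take $N=2M$ with $M$ odd, put $L=N/\varrho$, and let $M\to\infty$. Constants $C$ may change from line to line but do not depend on $L$. The sign $\asymp$ means equality up to such constants, and $\sim$ means that the ratio tends to $1$. Latin indices $j,l$ run from $1$ to $N$, and Greek indices $\alpha,\beta$ from $1$ to $M$.

A bar denotes a set of variables. We put
\begin{gather*}
g(x,y)=\frac{i}{x-y},\qquad f=1+g,\qquad \theta_n(x)=2\arctan\frac{2x}n,\\
\phi(u)=\prod_j(u-k_j),\qquad Q(u)=\prod_\alpha(u-\La_\alpha).
\end{gather*}
If an argument of $f$ or $g$ is a set, the product over this set is understood.

\subsection{Bethe functions}

The facts in this subsection are standard \cite{Yan67,EFGKK05,KNS11}. A state is determined by its restriction to $D=\{0<x_1<\dots<x_N<L\}$, which takes values in $(\mathbb C^2)^{\otimes N}$. We use the scalar product of $L^2(D)$. Let $P_{jl}$ be the permutation of two spins, and let
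\begin{gather*}
R_{jl}(d)=\frac{d+iP_{jl}}{d+i},\qquad
X_j=R_{j,j-1}\cdots R_{j1}R_{jN}\cdots R_{j,j+1},\qquad Y_j=e^{ik_jL}X_j ,
\end{gather*}
where $R_{jl}=R_{jl}(k_j-k_l)$. For real $\bk$ the $Y_j$ are commuting unitary matrices. Define
\begin{gather*}
\Psi(x,\bk)=\sum_{w\in S_N}\sgn(w)\,e^{i\sum_jk_{w(j)}x_j}\check R_w(\bk).
\end{gather*}
Here $\check R_w$ is a product over adjacent transpositions, in which the exchange of the momenta $k,k'$ at the places $j,j+1$ contributes $P_{j,j+1}R_{j,j+1}(k-k')$. If $Y_ja=a$ for all $j$, we call $\Psi(\cdot,\bk)a$ an \emph{on-shell Bethe function}. It is an eigenfunction with energy $\sum k_j^2$ and momentum $\sum k_j$. For $a\ne0$ it vanishes exactly when two of the $k_j$ coincide.

Let $t_n(u)=\tr\prod_{l=N}^1(u-k_l+i\vec S\cdot\vec\sigma_l)$ be the transfer matrix with auxiliary spin $n/2$. These matrices commute, are Hermitian for real $u$, and $t_1(k_j+i/2)=\phi(k_j+i)X_j$. Their joint eigenvalues $T_n(u)$ are real polynomials with leading term $(n+1)u^N$. We have $T_0=\phi$ and, for real $x$ and $n\geq1$,
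\begin{gather}
|T_n(x+\tfrac i2)|^2=|\phi(x+i\tfrac{n+1}2)|^2+T_{n-1}(x)T_{n+1}(x),\label{Tsys}\\
|T_n(x+\tfrac i2)|\le(n+1)\,|\phi(x+i\tfrac{n+1}2)|.\label{Tbd}
\end{gather}
The first formula is the fusion relation. The second holds because at $u=x+i/2$ the $l$-th factor of $t_n$ is a normal matrix with eigenvalues $x-k_l\pm i(n+1)/2$.

Put $u_\alpha=\La_\alpha+i/2$. The spin Bethe vector $a(\bk,\bar\La)$ has the components
\begin{gather}\label{spinBV}
a_{\bar y}=\operatorname{Sym}_{\bar u}\ \prod_{\alpha<\beta}f(u_\beta,u_\alpha)\prod_\alpha\Bigl(g(k_{y_\alpha},u_\alpha)\prod_{l<y_\alpha}f(k_l,u_\alpha)\Bigr),
\end{gather}
where $y_1<\dots<y_M$ are the places of the down spins and $\operatorname{Sym}$ is the sum over permutations. The matrix $\check R_w$ acts on this vector by permuting the $k_j$. We write $\psi(\bk,\bar\La)=\Psi(\cdot,\bk)a(\bk,\bar\La)$ and introduce the counting functions
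\begin{gather*}
\xi(\lambda)=\sum_j\theta_1(\lambda-k_j)-\sum_\beta\theta_2(\lambda-\La_\beta),\qquad
z(x)=Lx+\sum_\alpha\theta_1(x-\La_\alpha).
\end{gather*}
If
\begin{gather}\label{BEs}
\xi(\La_\alpha)=\pi(2\alpha-M-1),
\end{gather}
then $a(\bk,\bar\La)$ is a singlet eigenvector of $t_1(u)$ with the eigenvalue
\begin{gather}\label{TQ}
\bigl[\phi(u+\tfrac i2)Q(u-i)+\phi(u-\tfrac i2)Q(u+i)\bigr]/Q(u).
\end{gather}
In this case $Y_ja=-e^{iz(k_j)}a$, so $\psi(\bk,\bar\La)$ is on-shell provided
\begin{gather}\label{BEc}
z(k_j)=2\pi I_j,\qquad I_j\in\mathbb Z+\tfrac12 .
\end{gather}
Summing \eqref{BEs} gives $\sum_{j,\alpha}\theta_1(k_j-\La_\alpha)=0$. Hence the momentum is $2\pi\sum I_j/L$.

\subsection{Positivity of the ground state}\label{SS-P}

Every spin multiplet has a member with $S^z=0$. In this sector multiply the component $\psi_{\bar y}(x)$ by $(-1)^{y_1+\dots+y_M}$. Since $M$ is odd, the result is a single-valued function on the connected space of configurations of $M$ up and $M$ down particles on the ring. The Hamiltonian becomes $-\Delta$ plus the repulsive potential, with Dirichlet conditions where two equal spins meet. By the Perron--Frobenius theorem the normalized ground state $\Omega$ is unique and positive.

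Write $E_0$ for its energy and $\langle F\rangle=\langle\Omega,F\Omega\rangle$. For smooth functions $F$, $F'$ of the configuration, integration by parts gives
\begin{gather}\label{GSR}
(H-E_0)F\Omega=-(\Delta F)\Omega-2\nabla F\cdot\nabla\Omega,\qquad
\langle F'\Omega,(H-E_0)F\Omega\rangle=\langle\nabla\overline{F'}\cdot\nabla F\rangle .
\end{gather}
The sum rule \eqref{fsum} is a special case.

\subsection{Integral equations}

Let
\begin{gather*}
s(x)=\frac1{2\cosh\pi x},\qquad J(x)=\frac{(s*\theta_1')(x)}{2\pi}=\int_{\mathbb R}\frac{e^{i\omega x}}{1+e^{|\omega|}}\frac{d\omega}{2\pi},\qquad \Theta(x)=2\pi\int_0^xJ .
\end{gather*}
The kernel $J$ is positive, even and decreasing on $\mathbb R_+$, with $\int J=1/2$ and $J(0)=\pi^{-1}\log2$. The root density $\rho$ and the dressed energy $\varepsilon$ are defined on $\mathbb R$ by
\begin{gather*}
\rho(x)=\frac1{2\pi}+\int_{-q}^qJ(x-y)\rho(y)\,dy,\qquad
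\varepsilon(x)=x^2-\mu+\int_{-q}^qJ(x-y)\varepsilon(y)\,dy .
\end{gather*}
The numbers $q\le\pi\varrho$ and $\mu$ are uniquely fixed by $\int_{-q}^q\rho=\varrho$ and $\varepsilon(\pm q)=0$. The sound velocity and the Luttinger parameter are
\begin{gather}\label{vK}
v=\frac{\varepsilon'(q)}{2\pi\rho(q)},\qquad K=2\pi^2\rho(q)^2 .
\end{gather}
Differentiation gives
\begin{gather}\label{eps1}
\varepsilon'(x)=2x+\int_{-q}^qJ(x-y)\varepsilon'(y)\,dy .
\end{gather}
Since $J(x-y)\ge J(x+y)$ for $x,y\ge0$, we have $\varepsilon'(x)\ge2x$ for $x\ge0$. Thus $\varepsilon(x)$ has the sign of $x^2-q^2$, and $|\varepsilon(x)|\ge|x^2-q^2|$. Differentiating \eqref{eps1} and integrating against $\rho$ over $[-q,q]$ we get $\varepsilon'(q)\rho(q)=\varrho$, that is,
\begin{gather}\label{Gal}
vK=\pi\varrho .
\end{gather}

\section{Main results}\label{S-MR}

For a trigonometric polynomial $\varphi(x)=\sum_{n\ne0}\hat\varphi(n)e^{2\pi inx}$ define the charge and spin fluctuations
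\begin{gather*}
\cN_\varphi=\sum_j\varphi(x_j/L),\qquad \cS_\varphi=\sum_j\sigma_j^z\varphi(x_j/L),\qquad
\cN_\varphi(t)=e^{itLH}\cN_\varphi e^{-itLH}.
\end{gather*}
For $\varphi=e^{2\pi inx}$ we write $\cN_n$ and $\cS_n$. The following theorems hold for every $\varrho>0$, and hence for every repulsive coupling.

\begin{thm}[Landau criterion]\label{T-L}
There is a constant $C$ such that, for all large $N$, every eigenstate with energy $E$ and momentum $|p|\le\pi\varrho/2$ satisfies $E-E_0\ge|p|/C$. Moreover,
\begin{gather}\label{SFbd}
\|\cN_n\Omega\|^2+\|\cS_n\Omega\|^2\le C|n|,\qquad 0<|n|\le N/4 .
\end{gather}
\end{thm}

\begin{thm}[Dynamic structure factor]\label{T-S}
Fix $n\ge1$ and put $p=2\pi n/L$. Then
\begin{gather*}
\sum_\psi|\langle\psi,\cN_n\Omega\rangle|^2\,\delta_{(E_\psi-E_0)/p}\ \longrightarrow\ 2Kn\,\delta_v
\end{gather*}
weakly, with convergence of the total mass and of the first moment.
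\end{thm}

\begin{thm}[Scaling limit]\label{T-G}
Let $\varphi_1,\dots,\varphi_m$ be real trigonometric polynomials with zero mean, and let $t_1,\dots,t_m\in\mathbb R$. Then
\begin{gather}\label{Weyl}
\bigl\langle e^{i\cN_{\varphi_1}(t_1)}\cdots e^{i\cN_{\varphi_m}(t_m)}\bigr\rangle\longrightarrow
\exp\Bigl(-\frac12\sum_aW_{aa}-\sum_{a<b}W_{ab}\Bigr),\\
W_{ab}=2K\sum_{n\ne0}|n|\,\overline{\hat\varphi_a(n)}\,\hat\varphi_b(n)\,e^{-2\pi iv|n|(t_a-t_b)}.\nonumber
\end{gather}
Furthermore,
\begin{gather}\label{indep}
\bigl\langle e^{i\cN_{\varphi_1}+i\cS_{\varphi_2}}\bigr\rangle-e^{-W_{11}/2}\bigl\langle e^{i\cS_{\varphi_2}}\bigr\rangle\longrightarrow0 .
\end{gather}
\end{thm}

The right-hand side of \eqref{Weyl} is the vacuum correlation function of a free massless boson on a circle. The spin modes are tight by \eqref{SFbd}. Hence \eqref{indep} says that spin and charge are independent in every limit of their joint equal-time distribution.

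\section{On-shell Bethe functions}\label{S-OS}

This section is preparatory. It contains proofs of three properties of the Bethe ansatz that are usually taken for granted.

\subsection{Completeness}

The proof below is a periodic version of the contour shift argument of \cite{HO97}; compare also \cite{LSW20}.

\begin{lem}\label{L-comp}
The on-shell Bethe functions with real $\bk$ span the Hilbert space.
\end{lem}

\begin{proof}
Let $x,y\in D$ and $\bar m\in\mathbb Z^N$. The term $w$ of $\Psi(x,\bk)Y_1^{m_1}\cdots Y_N^{m_N}e^{-i\bk\cdot y}$ contains the exponential $e^{i\bk\cdot d}$ with $d_j=x_{w^{-1}(j)}+m_jL-y_j$. Move the particles around the ring from $y$ to $y+d$ with constant velocities. By the Yang--Baxter equation and unitarity, the matrix coefficient of this term is a signed permutation times a product of factors $R_{jl}(k_j-k_l)$, one for each time that $j$ overtakes $l$. For every such factor $d_j>d_l$. Since $\|R_{jl}(\cdot)\|\le1$ in the upper half-plane, the shift $\bk\to\bk+id/2t$ gives
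\begin{gather}\label{heat}
\Bigl\|\int e^{-t|\bk|^2}(\text{term }w)\,\frac{d\bk}{(2\pi)^N}\Bigr\|\le(4\pi t)^{-N/2}e^{-|d|^2/4t},\qquad t>0 .
\end{gather}

For $0<r<1$ consider the matrix measure $\nu_r=\sum_{\bar m}\prod_jr^{|m_j|}Y_j^{m_j}\,d\bk/(2\pi)^N$. It is positive, being a product of commuting Poisson kernels. By \eqref{heat} with $w=1$ and $x=y$, the integral $\int e^{-t|\bk|^2}d\nu_r$ is bounded uniformly in $r$ for every $t$. The same holds if one Poisson kernel is omitted. It follows that $\int e^{-t|\bk|^2}|Y_j-1|^2d\nu_r=O(1-r)$. Hence a subsequence of $\nu_r$ converges, as $r\to1$, to a measure $\nu$ with $(Y_j-1)\nu=0$ for all $j$.

If $\chi$ is orthogonal to all on-shell functions, we conclude that
\begin{gather*}
\int_Ddx\,\chi(x)^*\int\Psi(x,\bk)\,e^{-t|\bk|^2-i\bk\cdot y}\,d\nu(\bk)=0 .
\end{gather*}
The inner integral is the sum over $(w,\bar m)$ of the integrals in \eqref{heat}. The term $(1,0)$ is the free heat kernel. In all other terms $|d|\ge\dist(y,\partial D)$. Letting $t\to0$ we obtain $\chi=0$.
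\end{proof}

\subsection{Spin rapidities}

Put $\kappa=\pi\varrho+1$ and $\cI=[-\kappa-1,\kappa+1]$. We abbreviate $\xi'_\alpha=\xi'(\La_\alpha)$, $z'_j=z'(k_j)$, and define
\begin{gather*}
G_{\alpha\beta}=\xi'_\alpha\delta_{\alpha\beta}+\theta_2'(\La_\alpha-\La_\beta),\qquad A_{\alpha j}=\theta_1'(\La_\alpha-k_j),\qquad B=A^TG^{-1}A .
\end{gather*}
We call a function $\cZ$ \emph{admissible} for $\bk$ if
\begin{gather}\label{adm}
\cZ(x)=Lx+\sum_l\Theta(x-k_l)+O(1/L)\qquad\text{in }C^2(\cI).
\end{gather}
The spin rapidities of a singlet are unbounded as $N\to\infty$, and we need to control all of them. We use an exact equation for the counting function of the type introduced in \cite{dVW85}; see \cite{Koz18} for rigorous results on the homogeneous chain.

\begin{lem}\label{L-spin}
For large $N$, the system \eqref{BEs} has a real solution $\La_1<\dots<\La_M$ that is smooth on the cube $|k_j|\le\kappa$ and has the following properties, uniformly on this cube.
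\begin{itemize}
\item[\rm(a)] $\xi'_\alpha\asymp\min(\alpha,M+1-\alpha)$ and $\La_{\alpha+1}-\La_\alpha\asymp1/\xi'_\alpha$. Within distance $1$ of $\La_\alpha$ we have $|\xi''|\le C\xi'_\alpha$. Moreover, $G\ge\diag(\xi'_\alpha)$ and $a(\bk,\bar\La)\ne0$.
\item[\rm(b)] The function $z$ is admissible.
\item[\rm(c)] $|\partial\La_\alpha/\partial k_l|\le C/\xi'_\alpha$ and $B_{jl}=2\pi J(k_j-k_l)+o(1)$.
\item[\rm(d)] The Jacobian $\cJ=\diag(z'_j)-B$ of the map $\bk\mapsto(z(k_j))_j$ is symmetric. Its row sums equal $L$, and its off-diagonal entries lie in $[-2,0]$.
\end{itemize}
\end{lem}

Comparing sums with integrals, we see that (a) implies
\begin{gather}\label{sums}
\sum_\alpha\frac1{\xi'_\alpha}\le C\log L,\qquad
\sum_\alpha\frac1{\xi'_\alpha(1+(x-\La_\alpha)^2)}\le C,\qquad
\sum_{\beta\ne\alpha}\frac1{\xi'_\beta(\La_\alpha-\La_\beta)^2}\le C\xi'_\alpha .
\end{gather}

\begin{proof}
(a) Put $b(\lambda)=\xi(\lambda)-\pi\sum_\alpha\sgn(\lambda-\La_\alpha)$. Then $\sum_\beta\theta_2(\lambda-\La_\beta)=\theta_2'*(\xi-b)/2\pi$. Inverting the convolution operator, we find that the definition of $\xi$ is equivalent to
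\begin{gather}\label{NLIE}
\xi=\xi_0+J*b,\qquad \xi_0(\lambda)=\sum_j\arctan\sinh\pi(\lambda-k_j).
\end{gather}
Let $\cI_0$ be the interval where $|\xi_0|\le\pi M-\pi/2$. For $|\lambda|\ge\kappa$ the inequality $\sin y\ge2y/\pi$ gives $\xi_0'\ge2(\pi M-|\xi_0|)$. For $|\lambda|\le\kappa$ we have $\xi_0'\asymp N$. Hence $\xi_0'\ge\pi$ on $\cI_0$. On the whole line,
\begin{gather}\label{xi0}
\xi_0'\asymp\pi M-|\xi_0|\asymp Ne^{-\pi|\lambda|},\qquad |\xi_0^{(m)}|\le C_m\xi_0'\quad(m\ge1).
\end{gather}

Let $\mathcal C$ be the set of functions $\zeta$ with $|\zeta|\le\pi/2$ and Lipschitz constant at most $2\log2$. It is convex and compact for locally uniform convergence. For $\zeta\in\mathcal C$ put $\xi=\xi_0+\zeta$. Since $2\log2<\pi/2$, we have $\xi'\ge\xi_0'/2$ on $\cI_0$. Outside $\cI_0$ we have $\pi M-\pi<|\xi|<\pi M+\pi/2$. So $\xi$ takes each of the values \eqref{BEs} at exactly one point $\La_\alpha$, this point lies in $\cI_0$, and the corresponding function $b$ satisfies $|b|\le\pi$. As $\|J\|_1=1/2$ and $\|J'\|_1=2J(0)$, we get $J*b\in\mathcal C$. The map $\zeta\mapsto J*b$ is continuous, and Schauder's theorem gives an ordered solution of \eqref{BEs} with $|b|\le\pi$.

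For every such solution the estimates in (a) follow from \eqref{NLIE} and \eqref{xi0}. The kernel $\theta_2'$ is positive definite, so $G\ge\diag(\xi'_\alpha)$. Since $G$ is the Jacobian of \eqref{BEs}, the solution extends locally in $\bk$. The condition $|b|\le\pi$ persists, because the crossings are transversal and $\xi(\pm\infty)=\pm\pi M$. For fixed $N$ the roots stay bounded and separated. Thus these solutions form a covering of the cube, and we choose one sheet. The squared norm of $a(\bk,\bar\La)$ is a non-zero multiple of $\det G$ by the Gaudin--Korepin formula \cite{Kor82}.

(b) We have $\sum_\alpha\theta_1(x-\La_\alpha)=\theta_1'*(\xi-b)/2\pi=\sum_l\Theta(x-k_l)-(s*b)(x)$. Let $x\in\cI$. By \eqref{xi0} the complement of $\cI_0$ contributes $O(1/N)$ to $s*b$. On $\cI_0$ take $\xi$ as the integration variable. Then $b$ is a periodic function of $\xi$ with zero mean. It is multiplied by $s(x-\lambda)/\xi'(\lambda)$, whose $m$-th derivative in $\xi$ is $O(N^{-1}(\xi')^{-m})$. Two integrations by parts give the bound $CN^{-1}(1+\int_{\cI_0}d\lambda/\xi')\le C/N$. Derivatives in $x$ are treated in the same way.

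(c) The vector $y=\partial\bar\La/\partial k_l$ solves $(Gy)_\alpha=A_{\alpha l}$. Hence $\sum\xi'_\alpha y_\alpha^2\le\sum A_{\alpha l}^2/\xi'_\alpha\le C$. By the Cauchy--Schwarz inequality and \eqref{sums}, the sum $\sum_\beta\theta_2'(\La_\alpha-\La_\beta)y_\beta$ is bounded, and therefore so is $\xi'_\alpha y_\alpha$.

Now put $y^0_\alpha=2\pi s(\La_\alpha-k_l)/\xi'_\alpha$. On compact sets $\La_{\alpha+1}-\La_\alpha\sim2\pi/\xi'_\alpha\to0$. Since $2\pi s+\theta_2'*s=\theta_1'$, the residual $r_\alpha=A_{\alpha l}-(Gy^0)_\alpha$ tends to zero for bounded $\La_\alpha$. Also $|r_\alpha|\le C/(1+\La_\alpha^2)$, so $\sum r_\alpha^2/\xi'_\alpha\to0$. It follows that $B_{jl}=\sum_\alpha A_{\alpha j}y^0_\alpha+o(1)=2\pi J(k_j-k_l)+o(1)$.

(d) The row sums are given by translation invariance of \eqref{BEs}. We have $-iR_{jl}^{-1}R_{jl}'(d)=(1-P_{jl})/(1+d^2)$, and this matrix lies between $0$ and $2$. For $l\ne j$ only one factor of $Y_j$ depends on $k_l$. First-order perturbation theory for the eigenvalue $-e^{iz(k_j)}$ of the unitary matrix $Y_j$ gives $\cJ_{jl}\in[-2,0]$.
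\end{proof}

By (d), the matrix $\cJ$ and all its averages have non-negative inverses with row sums $1/L$. Also $z(k_j)=0$ at $\bk=0$. Continuation along the ray $t\bar I$, $0\le t\le1$, shows that \eqref{BEc} has a unique solution in the cube whenever $2\pi|I_j|<\kappa L$ for all $j$. This solution satisfies $\max|k_j|\le2\pi\max|I_j|/L$. Since $z$ is increasing, distinct $I_j$ give distinct $k_j$.

\subsection{The ground state}

\begin{lem}\label{L-gs}
The solution with $I_j=j-(N+1)/2$ gives the ground state $\Omega$. For this solution $z'=2\pi L\rho+O(1/L)$ on $\cI$, and $z^{-1}(\pm\pi N)=\pm q+O(L^{-2})$.
\end{lem}

\begin{proof}
We first show that at $\bk=0$ the vector $a$ is the ground state of the Heisenberg chain $\sum_jP_{j,j+1}$. Partial fractions and \eqref{BEs} give, as in \cite{PS99}, a real rational function $F(u)=u+\sum_\alpha c_\alpha/(u-\La_\alpha)$ such that the polynomials
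\begin{gather*}
T_n^0(u)=-iQ(u^+)Q(u^-)\bigl[F(u^+)-F(u^-)\bigr],\qquad u^\pm=u\pm i\tfrac{n+1}2,
\end{gather*}
satisfy $T^0_0=\phi$. They obey \eqref{Tsys} identically, and $T_1^0$ equals \eqref{TQ}. Since $\phi(x)=x^N\ge0$, we have $\im F\ge0$ on the line $\im u=1/2$. By the maximum principle, $\im F(u)\ge\im u-1/2$ above this line. Hence for $n\ge1$ the polynomial $T_n^0$ has no zeros in the strip $|\im u|\le1/2$ and is positive on $\mathbb R$.

For any joint eigenvalue $(T_n)$ let $D_n$ be the supremum of $|T_n/T_n^0|$ in this strip. Then $D_0=1$ and $D_n\ge1$. The maximum principle with \eqref{Tsys} and \eqref{Tbd} gives $D_n^2\le D_{n-1}D_{n+1}$ and $D_n\le n+1$. Thus $\log D_n$ is convex and sublinear, so $D_1=1$. At $y=1/2$ we have $|T_1(iy)|=|T_1^0(iy)|$, whence $\partial_y\log|T_1(iy)/T_1^0(iy)|\ge0$ at this point. But $\partial_y\log t_1(iy)=\sum_jP_{j,j+1}$ there. So $a$ is the Heisenberg ground state, and the numbers $(-1)^{\sum y_\alpha}a_{\bar y}$ are positive up to a common factor \cite{LM62}.

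Now keep $N$ fixed, increase $L$, and rescale the ring to unit length. Both $\Omega$ and the normalized Bethe function vary continuously. The modulus of their overlap is $0$ or $1$, so it is constant. As $L\to\infty$ we have $\bk\to0$ and $Lk_j\to2\pi I_j$. The Bethe function therefore tends to a multiple of $a\prod_{j<l}\sin\pi(x_l-x_j)$, which is positive in the representation of Section~\ref{SS-P}. The functions $\Omega$ are positive and bounded in $H^1$, so a subsequence converges to a non-negative unit vector. Hence the overlap is not zero.

Finally, return to $L=N/\varrho$. Let $U=z^{-1}[-\pi N,\pi N]$ and $\sigma=z'/2\pi L$. Lemma~\ref{L-spin}(b), the midpoint rule in the variable $z$, and $\sum k_j=0$ give
\begin{gather*}
\sigma(x)=\frac1{2\pi}+\int_UJ(x-y)\sigma(y)\,dy+O(L^{-2}),\qquad \int_U\sigma=\varrho,\qquad\int_Ux\sigma\,dx=O(L^{-2}).
\end{gather*}
The solution of the first equation without the error term is symmetric about the center of $U$. Its integral increases with $|U|$ at a rate of at least $1/2\pi$. This determines the length and the center of $U$, and then $\sigma$, up to $O(L^{-2})$.
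\end{proof}

\section{Lower bound on excitation energies}\label{S-L}

Put $\mathcal E_L=\mu N+\frac L{2\pi}\int_{-q}^q\varepsilon$.

\begin{lem}\label{L-L}
We have $E_0\le\mathcal E_L+C/L$. Every eigenstate with energy $E$ and momentum $p$ satisfies
\begin{gather*}
E\ge\mathcal E_L+C^{-1}\dist(p,\pi\varrho\,\mathbb Z)-C/L .
\end{gather*}
\end{lem}

We first deduce Theorem~\ref{T-L}. The lemma gives $E-E_0\ge|p|/C$ for $2\pi m/L\le|p|\le\pi\varrho/2$, where $m$ is a fixed large integer. Let $\chi$ be a normalized eigenfunction with $S^z=0$ and $0<|p|<2\pi m/L$, in the representation of Section~\ref{SS-P}. The function $\chi_m=|\chi|(\chi/|\chi|)^m$ lies in the form domain and has momentum $mp$. Moreover,
\begin{gather*}
|\nabla\chi_m|^2=m^2|\nabla\chi|^2-(m^2-1)\bigl|\nabla|\chi|\bigr|^2 .
\end{gather*}
The mean energy of $|\chi|$ is at least $E_0$, so that of $\chi_m$ is at most $E_0+m^2(E-E_0)$. The momentum $mp$ is in the range already covered, hence $m^2(E-E_0)\ge m|p|/C$. This proves the first assertion. By \eqref{GSR}, both $\cN_n\Omega$ and $\cS_n\Omega$ satisfy the sum rule \eqref{fsum}, and \eqref{SFbd} follows.

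\subsection{Proof of Lemma~\ref{L-L}}

We do not classify the spin states. We show instead that any spin eigenvalue can only push the momenta $k_j$ apart, and then estimate the cost of the resulting gaps.

\medskip\noindent{\bf Energy.}
Suppose that $\cZ$ is admissible for $\bk$ and that the numbers $y_j=\cZ(k_j)$, $|k_j|\le\kappa$, are at mutual distances at least $2\pi$. Let $U$ be the union of the cells $\cZ^{-1}[y_j-\pi,y_j+\pi]$. The equation for $\varepsilon$ and \eqref{adm} give
\begin{gather*}
\sum_jk_j^2=\mathcal E_L+\sum_j\varepsilon(k_j)-\frac1{2\pi}\int_{-q}^q\varepsilon\,d\cZ+O(1/L).
\end{gather*}
We have $\cZ'\asymp L$ and $\cZ''=O(L)$, so the midpoint rule has an error $O(L^{-2})$ on each cell. Therefore
\begin{gather}\label{Edelta}
\sum_jk_j^2=\mathcal E_L+\Delta+O(1/L),\qquad
\Delta=\frac1{2\pi}\int_{U\triangle[-q,q]}|\varepsilon|\,d\cZ+\sum_{|k_j|>\kappa}\varepsilon(k_j)\ge0 .
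\end{gather}
For the ground state take $\cZ=z$. Lemma~\ref{L-gs} then gives the first assertion.

\medskip\noindent{\bf Counting function of an arbitrary state.}
By Lemma~\ref{L-comp} it suffices to consider distinct real $k_j$ and a joint eigenvalue $(T_n)$ with
\begin{gather}\label{BEgen}
e^{ik_jL}\,T_1(k_j+\tfrac i2)=\phi(k_j+i).
\end{gather}
We may assume that $E\le\mathcal E_L+1$. Then at least half of the $k_j$ lie in a fixed bounded interval.

Put $\Upsilon(u)=\phi(u)T_2(u)/\bigl(\phi(u+i)\phi(u-i)\bigr)$. By \eqref{Tsys}, $|T_1(x+i/2)/\phi(x+i)|^2=1+\Upsilon(x)$. The quotient $\Upsilon(u)/\prod_j\tanh\frac\pi2(u-k_j)$ is bounded and analytic in the strip $|\im u|\le1/2$. By \eqref{Tbd} its modulus is at most $3$ on the boundary. Hence
\begin{gather}\label{Ybd}
|\Upsilon(u)|\le3\exp\bigl(-Ne^{-\pi|\operatorname{Re}u|}/C\bigr),\qquad|\im u|\le1/4 .
\end{gather}
Let $w=\log(1+\Upsilon)$ on $[-\kappa-2,\kappa+2]$ and $w=\log(1+|\Upsilon|)$ on the rest of the real line. The function $s*w$ is analytic in the strip, with boundary values
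\begin{gather*}
(s*w)(x+\tfrac i2)=\frac{w(x)}2-i\eta_0(x),\qquad \eta_0(x)=\mathrm{p.v.}\!\int\frac{w(y)\,dy}{2\sinh\pi(x-y)} .
\end{gather*}
By \eqref{Ybd} and the Cauchy estimates, $\eta_0=O(1/N)$ in $C^2(\cI)$. Thus $\cZ(x)=Lx+\sum_l\Theta(x-k_l)-\eta_0(x)$ is admissible.

The function
\begin{gather*}
\gamma(u)=2\,\frac{\Gamma(\frac54+\frac{iu}2)\Gamma(\frac54-\frac{iu}2)}{\Gamma(\frac34+\frac{iu}2)\Gamma(\frac34-\frac{iu}2)}
\end{gather*}
satisfies $|\gamma(u)|\asymp1+|u|$ in the strip, and $\gamma(x+i/2)=-i(x+i)e^{i\Theta(x)}$. Therefore
\begin{gather*}
\mathsf f(u)=T_1(u)\,e^{-(s*w)(u)}\prod_l\gamma(u-k_l)^{-1}
\end{gather*}
is real on $\mathbb R$ and bounded by $1$ in the strip. For $x\in\cI$ we have $\mathsf f(x+i/2)=e^{-i\eta(x)}$ with a smooth real function $\eta$. The Schwarz--Pick lemma for the points $x\pm iy$ reads $1-|\mathsf f|^2\ge2|\im\mathsf f|\cot\pi y$ at $x+iy$. As $y\to1/2$ it becomes
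\begin{gather}\label{Pick}
\eta'(x)\ge\pi|\sin\eta(x)|,\qquad x\in\cI .
\end{gather}

For $k_j\in\cI$, equation \eqref{BEgen} says that $\cZ(k_j)-\eta(k_j)\in\pi+2\pi\mathbb Z$. We claim that $\cZ-\eta$ is strictly increasing on $\cI$. Up to a constant it equals $Lx+\arg[T_1(x+i/2)/\phi(x+i)]$. The function in brackets is bounded and analytic in the upper half-plane. Divide it by the outer function with boundary modulus $e^{w/2}$, whose argument has a bounded derivative on $\cI$. The quotient is bounded by $1$ and is unimodular on $\cI$, so its argument is non-decreasing there. Hence $(\cZ-\eta)'\ge L-C>0$.

Number the $k_j$ in increasing order and put $y_j=\cZ(k_j)$. For roots in $\cI$ we have obtained
\begin{gather}\label{gaps}
y_{j+1}-y_j-2\pi\ge\eta(k_{j+1})-\eta(k_j)\ge0 .
\end{gather}
In particular, \eqref{Edelta} applies.

\medskip\noindent{\bf Momentum.}
It remains to prove that $\dist(p,\pi\varrho\mathbb Z)\le C\Delta+C/L$. We may assume $\Delta\le1/2$, and then all $|k_j|\le\kappa$. The gaps between the cells in $[-q/2,q/2]$ have total $\cZ$-length at most $C\Delta$. So every point of this interval is within $O(1/L)$ of a root. By \eqref{gaps}, $\eta$ varies by at most $C\Delta$ on $[-q/3,q/3]$. By \eqref{Pick}, $|\sin\eta|\le C\Delta$ there. If $k_l$ is the root nearest to $0$, it follows that $\dist(y_l,\pi\mathbb Z)\le C\Delta$.

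Let $y_j^*=y_l+2\pi(j-l)$. Let $W$ and $W^*$ be the unions, over $j>l$, of the intervals of length $2\pi$ centered at $y_j$ and at $y_j^*$ respectively. Among all subsets of $[y_l+\pi,\infty)$, the interval $W_0=[y_l+\pi,\cZ(q)]$ minimizes the integral of $y-\cZ(q)$. Hence
\begin{gather*}
0\le2\pi\sum_{j>l}(y_j-y_j^*)=\Bigl(\int_W-\int_{W^*}\Bigr)(y-\cZ(q))\,dy\le\int_{W\triangle W_0}|y-\cZ(q)|\,dy\le CL\Delta .
\end{gather*}
In the last step we used $|\cZ(x)-\cZ(q)|\le CL|\varepsilon(x)|$ for $x\in\cI$, $x\ge-q/3$. The same argument applies to $j<l$. Since $\Theta$ is odd,
\begin{gather*}
Lp=\sum_jy_j+O(1)=Ny_l+\pi N(N+1-2l)+O(L\Delta+1).
\end{gather*}
The right-hand side is within $C(L\Delta+1)$ of $\pi N\mathbb Z$. \qed

\section{Form factors of the density}\label{S-FF}

Fix $n\ge1$ and put $p=2\pi n/L$. Constants may now depend on $n$. For $N-n<h\le N$, replace the ground state quantum number $I_h$ by $I_h+n$. We obtain a normalized eigenfunction $\psi_h$ with momentum $p$, and we denote its energy by $E_h$.

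\begin{lem}\label{L-FF}
The $n$ functions $\psi_h$ are orthogonal, and
\begin{gather*}
E_h-E_0\sim vp,\qquad|\langle\psi_h,\cN_n\Omega\rangle|^2\longrightarrow2K .
\end{gather*}
\end{lem}

Theorem~\ref{T-S} follows at once. By \eqref{Gal}, these states contribute $2Knvp\,(1+o(1))=Np^2(1+o(1))$ to \eqref{fsum}. Let $r_n$ be the component of $\cN_n\Omega$ orthogonal to all of them. Then
\begin{gather}\label{rem}
L\langle r_n,(H-E_0)r_n\rangle\to0,\qquad\|r_n\|\to0 .
\end{gather}
The second limit follows from the first one by Theorem~\ref{T-L}, because $r_n$ has momentum $p$. The rest of this section proves the lemma.

\subsection{Composite model and scalar products}

Consider two sets of real parameters with the same cardinalities $N$ and $M$, which for the moment are arbitrary. Objects attached to the second set carry a tilde. Let $S_\ell$ be the scalar product of Bethe vectors of the $\mathfrak{gl}(2|1)$ generalized model \cite{HLPRS17}, with the $R$-matrix constant equal to $i$ and the vacuum ratios $r_1=1$, $r_3(x)=e^{i\ell x}$. The right vector has the parameters $(\bar u;\bk)$, and the left one $(\tilde u;\tk)$. The use of this model for the gas is customary (see, e.g., \cite{HPP21}). We verify the identification that we need:
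\begin{gather}\label{ident}
S_\ell=\frac{(-1)^Me^{i\ell\sum\tk_j}}{f(\bk,\bar u)}\prod_{j<l}g(k_j,k_l)g(\tk_l,\tk_j)
\int_{0<x_1<\dots<x_N<\ell}\psi(\tk,\tL)^*\,\psi(\bk,\bar\La)\,dx .
\end{gather}

The composite model formulas \cite[Section 3.1]{Fuk17} state that
\begin{gather}\label{compos}
S_{\ell+\ell'}=\sum e^{i\ell\sum\bk_\st+i\ell'\sum\tk_\so}\,
\frac{f(\bar u_\st,\bar u_\so)g(\bk_\so,\bk_\st)}{f(\bk_\st,\bar u_\so)}\,
\frac{f(\tilde u_\so,\tilde u_\st)g(\tk_\st,\tk_\so)}{f(\tk_\so,\tilde u_\st)}\,S_\ell(\so)S_{\ell'}(\st).
\end{gather}
The sum runs over partitions of the four sets into subsets $\so$, $\st$ with matching cardinalities. The right-hand side of \eqref{ident} satisfies the same relation. Indeed, cut $[0,\ell+\ell']$ at the point $\ell$. By \eqref{spinBV}, $\psi$ splits into a sum of products $\psi_\so\otimes\psi_\st$ with the coefficients $e^{i\ell\sum\bk_\st}f(\bar u_\st,\bar u_\so)f(\bk_\so,\bar u_\st)$ times the sign of the partition of $\bk$. Complex conjugation replaces $f(u_\alpha,u_\beta)$ by $f(u_\beta,u_\alpha)$ and $f(k_j,u_\alpha)$ by its inverse. This gives \eqref{compos}.

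Differentiating \eqref{compos} at $\ell'=0$ yields a linear system of differential equations in $\ell$. So it suffices to check \eqref{ident} to first order at $\ell=0$. The case $N=M=0$ is trivial. For $(N,M)=(0,1)$, $(1,0)$, $(1,1)$ the commutation relations give, respectively,
\begin{gather*}
S_\ell=0,\qquad S_\ell=g(\tk,k)\bigl(e^{i\ell k}-e^{i\ell\tk}\bigr),\qquad
S_\ell=\frac{g(k,u)g(\tk,\tilde u)}{f(k,u)f(\tk,\tilde u)}\,g(\tk,k)\bigl(e^{i\ell k}-e^{i\ell\tk}\bigr),
\end{gather*}
in agreement with \eqref{ident}.

If $\max(N,M)\ge2$, the integral is $O(\ell^2)$, and we must show the same for $S_\ell$. The scalar product is a polynomial in the values of $r_3$. Take the evaluation Verma module at a point $\zeta$ with $r_1=1$ and $r_3(x)=1+t\,g(x,\zeta)$. Each term of a Bethe vector contains at least $\max(N,M)$ off-diagonal entries of the monodromy matrix, and each of them is $O(1/\zeta)$. Hence the scalar product is $O(\zeta^{-4})$ for every $t$. Its constant term and its coefficient at $t\zeta^{-2}$ therefore vanish. These are, up to a factor, the value at $r_3=1$ and the derivative in the direction $\delta r_3(x)=x$. This proves \eqref{ident}.

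We now use two results of \cite{HLPRS17}. The first is that on-shell vectors with different sets of parameters are orthogonal \cite[Section 4]{HLPRS17}. By \eqref{ident}, the functions $\psi_h$ are orthogonal.

The second is the determinant formula \cite[Proposition 3.1 and Section 3.2]{HLPRS17}. Take two solutions of \eqref{BEs}, \eqref{BEc}, and shift all parameters of the second one by a real number $\vartheta$. This multiplies its wave function by $e^{i\vartheta\mathsf X}$, where $\mathsf X=\sum x_j$. The shifted parameters solve the Bethe equations with the twist $\diag(1,1,e^{-i\vartheta L})$. In terms of the shifted parameters, the formula reads
\begin{gather}\label{det}
|\langle\psi(\tk,\tL),\psi(\bk,\bar\La)\rangle|=\Xi\,\frac{|\det\cM|}{\prod_l|\varpi_l|},\\
\Xi=\Bigl|\frac{V(\bk)V(\tk)}{V(\bar\La)V(\tL)}\Bigr|\,\frac{\prod_{\alpha,\beta}|\La_\beta-\tL_\alpha+i|}{\prod_{j\ne l}|\tk_l-k_j|},\qquad
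\varpi_l=\frac{Q(\tk_l+\frac i2)}{\tilde Q(\tk_l+\frac i2)}\prod_{j\ne l}\frac{\tk_l-\tk_j}{\tk_l-k_j}.\nonumber
\end{gather}
Here $V$ is the Vandermonde product. The matrix $\cM$ has size $M+N$. With $d=\La_\beta-\tL_\alpha$, its blocks are
\begin{align*}
\cM_{\alpha\beta}&=\theta_2'(d)+\frac{e^{-i\tilde\xi(\La_\beta)}-1}{d(d-i)},\qquad
\cM_{\alpha l}=\theta_1'(\tk_l-\tL_\alpha),\qquad
\cM_{jl}=\delta_{jl}\,\varpi_l\,\frac{i(1+e^{iz(\tk_l)})}{\tk_l-k_l},\\
\cM_{j\beta}&=\frac{Q(\La_\beta+i)\,\tilde\phi(\La_\beta+\frac i2)}{\tilde Q(\La_\beta+i)\,\phi(\La_\beta+\frac i2)}
\Bigl[\theta_1'(\tk_j-\La_\beta)+\frac{i(e^{i\vartheta L}-1)}{\tk_j-\La_\beta+\frac i2}\Bigr].
\end{align*}
To obtain $\cM$ from the matrix of \cite{HLPRS17}, divide the column with argument $x$ by $f(x,\tilde u)/g(x,\tilde u)$ and change the sign of the first $M$ rows. Removable singularities are understood as limits in $\vartheta$. For two equal solutions the limit $\vartheta\to0$ gives the norm:
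\begin{gather}\label{norm}
\|\psi(\bk,\bar\La)\|^2=\Xi_0\det\cG,\qquad
\Xi_0=\frac{\prod_{\alpha,\beta}|\La_\beta-\La_\alpha+i|}{V(\bar\La)^2},\qquad
\cG=\begin{pmatrix}G&A\\A^T&\diag(z'_j)\end{pmatrix}.
\end{gather}

\subsection{Shifts of the Bethe parameters}

From now on $(\bk,\bar\La)$ is the ground state and $(\tk,\tL)$ is the state $\psi_h$, with $\vartheta=0$. Put $\epsilon_j=\tk_j-k_j$ and $\delta_\alpha=\tL_\alpha-\La_\alpha$. Let $\bar\cJ$ be the average of $\cJ$ over the segment joining $\bk$ and $\tk$. Then $(\bar\cJ\epsilon)_j=2\pi n\delta_{jh}$.

By Lemma~\ref{L-spin}(d), $\epsilon_j\ge0$ and $\sum\epsilon_j=p$, and $L\epsilon_j\le2p$ for $j\ne h$. Together with Lemma~\ref{L-spin}(c) and \eqref{sums} this gives
\begin{gather}\label{shifts}
\epsilon_j=O(L^{-2})\ \ (j\ne h),\qquad|\delta_\alpha|\le\frac C{L\xi'_\alpha},\qquad
\|\tilde z-z\|_{C^1(\mathbb R)}+\|\tilde\xi-\xi\|_{C^1(\mathbb R)}\le\frac CL .
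\end{gather}
In particular, $z(\tk_h)-z(k_h)=2\pi n+O(1/L)$. Since $k_h=q+O(1/L)$, Lemma~\ref{L-gs} yields
\begin{gather}\label{epsh}
p/\epsilon_h\longrightarrow2\pi\rho(q)=\sqrt{2K}.
\end{gather}
It also follows that for $j\ne l$ the distances $|k_l-k_j|$, $|\tk_l-k_j|$, $|\tk_l-\tk_j|$ are all $\asymp|l-j|/L$.

Put $y_j=\varepsilon'(k_j)/z'_j$. By Lemma~\ref{L-spin}(c), Lemma~\ref{L-gs} and \eqref{eps1}, we have $(\bar\cJ y)_l=2k_l+o(1)$ uniformly in $l$. As $\bar\cJ$ is symmetric,
\begin{gather*}
E_h-E_0=\sum_l(k_l+\tk_l)\epsilon_l=2\pi n\,y_h+o(1/L)=vp+o(1/L).
\end{gather*}

\subsection{Asymptotics of the determinant}

Let $\mathcal W=\diag(\xi'_\alpha,z'_j)$. For a matrix $\mathcal A$ put $\hat{\mathcal A}=\mathcal W^{-1/2}\mathcal A\mathcal W^{-1/2}$, and denote the Hilbert--Schmidt norm by $\|\cdot\|_2$. By \eqref{sums}, every column of the block $\hat A$ has squared norm $O(1/L)$, and $\|\hat\cG-1\|_2^2=O(\log L)$. Further, $\hat G\ge1$, and the Schur complement of $G$ in $\cG$ is $\cJ\ge L$. Block inversion gives $\|\hat\cG^{-1}\|\le C$.

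\medskip\noindent{\bf The minor at $\vartheta=0$.}
Let $\cM^\circ$ be the matrix $\cM$ with the row and the column $h$ replaced by those of $\mathcal W$. Let $m$ be the diagonal matrix with the entries
\begin{gather*}
m_\beta=\frac{\cM_{\beta\beta}-\theta_2'(\delta_\beta)}{\xi'_\beta},\qquad m_l=\frac{\cM_{ll}}{z'_l}\ \ (l\ne h),\qquad m_h=1 .
\end{gather*}
By \eqref{shifts},
\begin{gather*}
\tilde\xi(\La_\beta)-\tilde\xi(\tL_\beta)=-\delta_\beta\bigl(\xi'_\beta+O(1/L)\bigr),\qquad
z(\tk_l)-z(k_l)=\epsilon_lz'_l\bigl(1+O(L^{-2})\bigr)\quad(l\ne h),
\end{gather*}
and both quantities are $O(1/L)$. Consequently
\begin{gather*}
m_\beta=1+O(1/L),\qquad|m_\beta|=1+O\Bigl(\frac1{L\xi'_\beta}\Bigr),\\
m_l^{\pm1}=1+O\Bigl(\frac1{|l-h|}+\frac{\log L}L\Bigr),\qquad|m_l/\varpi_l|=1+O(L^{-2}),\qquad\varpi_h\to1 .
\end{gather*}
In particular, $|\det m|\sim\prod_l|\varpi_l|$.

Write $\cM^\circ m^{-1}=\cG+\mathcal E$. Outside the row and the column $h$, we have
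\begin{gather*}
|\mathcal E_{\beta\beta}|\le\frac CL,\qquad|\mathcal E_{\alpha\beta}|\le\frac C{L|\La_\alpha-\La_\beta|}\ \ (\alpha\neq\beta),\qquad\mathcal E_{jl}=0,\\
|\mathcal E_{\alpha l}|+|\mathcal E_{l\alpha}|\le CA_{\alpha l}\Bigl(\frac1{|l-h|}+\frac{\log L}L\Bigr).
\end{gather*}
The only other non-zero entries are $\mathcal E_{\alpha h}=\mathcal E_{h\alpha}=-A_{\alpha h}$. By \eqref{sums}, $\|\hat{\mathcal E}\|_2^2=O(1/L)$ and $\tr\hat{\mathcal E}=O(L^{-1}\log L)$. Therefore
\begin{gather*}
\log\det\bigl(1+\hat\cG^{-1}\hat{\mathcal E}\bigr)=\tr\hat{\mathcal E}+O\bigl(\|\hat\cG-1\|_2\|\hat{\mathcal E}\|_2+\|\hat{\mathcal E}\|_2^2\bigr)\to0 .
\end{gather*}
We conclude that
\begin{gather}\label{minor}
|\det\cM^\circ|\sim\det\cG\,\prod_l|\varpi_l|,\qquad\|(\hat\cM^\circ)^{-1}\|\le C .
\end{gather}

\noindent{\bf The derivative in $\vartheta$.}
We keep $\mathcal W$ fixed. Let $\mathsf r$ and $\mathsf c$ be the row and the column $h$ of $\cM$, with the diagonal entry set to zero. Then
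\begin{gather}\label{Schur}
\det\cM=\frac{\det\cM^\circ}{z'_h}\Bigl[\cM_{hh}-\mathsf r(\cM^\circ)^{-1}\mathsf c\Bigr].
\end{gather}
The bracket vanishes at $\vartheta=0$, since the two states have different momenta.

All derivatives below are taken at $\vartheta=0$. We have $\partial_\vartheta\log\varpi_l=O(L\log L)$. The explicit formulas give, for $\alpha\ne\beta$ and $l\ne h$,
\begin{gather*}
|\partial_\vartheta\cM_{\alpha\beta}|\le\frac{CL}{|\La_\alpha-\La_\beta|},\qquad
|\partial_\vartheta\cM_{\beta\beta}|\le C(\xi'_\beta)^2,\\
|\partial_\vartheta\cM_{j\beta}|\le\frac{CL}{1+|\La_\beta|},\qquad
|\partial_\vartheta\cM_{ll}|\le CL^2\log L .
\end{gather*}
The upper right block does not depend on $\vartheta$. Using \eqref{sums} we get $\|\partial_\vartheta\hat\cM^\circ\|=O(L^{3/2})$ and $\|\partial_\vartheta\mathsf r\,\mathcal W^{-1/2}\|=O(L)$, while $\mathsf r\mathcal W^{-1/2}$ and $\mathcal W^{-1/2}\mathsf c$ are bounded. So the derivative of the second term in the bracket is $O(L^{3/2})$.

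On the other hand, $1+e^{iz(\tk_h)}=O(1/L)$, and hence $|\partial_\vartheta\cM_{hh}|\sim z'_h/\epsilon_h\asymp L^2$. This term dominates. Equations \eqref{det}, \eqref{minor} and \eqref{Schur} now give
\begin{gather*}
|\langle\psi(\tk,\tL),\mathsf X\,\psi(\bk,\bar\La)\rangle|\sim\Xi\det\cG/\epsilon_h .
\end{gather*}
The estimates that we used are symmetric in the two states. So the same formula holds with $\tilde\cG$ in place of $\cG$. Multiplying the two formulas and using \eqref{norm}, we obtain
\begin{gather}\label{Xel}
|\langle\psi_h,\mathsf X\Omega\rangle|^2\sim\frac1{\epsilon_h^2}\,\frac{\Xi^2}{\Xi_0\tilde\Xi_0}.
\end{gather}

\noindent{\bf The prefactor.}
We have
\begin{gather*}
\frac{\Xi^2}{\Xi_0\tilde\Xi_0}=\prod_{j\ne l}\Bigl|1+\frac{\epsilon_j\epsilon_l}{(\tk_l-k_j)(k_l-\tk_j)}\Bigr|
\prod_{\alpha,\beta}\frac{|\La_\beta-\tL_\alpha+i|\,|\tL_\beta-\La_\alpha+i|}{|\La_\beta-\La_\alpha+i|\,|\tL_\beta-\tL_\alpha+i|}.
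\end{gather*}
By \eqref{shifts}, the logarithm of the first product is $O(1/L)$. That of the second is $O\bigl((\sum|\delta_\alpha|)^2\bigr)=o(1)$.

Finally, the matrix element of the density at the point $x$ equals $L^{-1}e^{-ipx}\langle\psi_h,\cN_n\Omega\rangle$. Integrating it against $x$ over $[0,L]$ gives $|\langle\psi_h,\cN_n\Omega\rangle|=p\,|\langle\psi_h,\mathsf X\Omega\rangle|$. Together with \eqref{Xel} and \eqref{epsh} this proves Lemma~\ref{L-FF}. \qed

\section{Scaling limit of the charge density}\label{S-SL}

It remains to prove Theorem~\ref{T-G}. Approximate eigenfunctions of a diffusion generator are approximately Gaussian when the products of their gradients are nearly constant. This is a form of Stein's method (see \cite{LLW19}). We combine it with Trotter's approximation argument \cite{Tro58}.

Put $\mathsf H=L(H-E_0)$ and $\|\psi\|_{\pm1}=\|(1+\mathsf H)^{\pm1/2}\psi\|$. If $|F|$ and $L|\nabla F|^2$ are uniformly bounded, then multiplication by $F$ is uniformly bounded in both norms. Indeed, for real $F$ with $|F|\le1/2$, the localization formula for the pair $F$, $\sqrt{1-F^2}$ and the inequality $\mathsf H\ge0$ give $\|F\psi\|_1\le C\|\psi\|_1$. The bound for $\|\cdot\|_{-1}$ follows by duality.

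Take finitely many distinct functions $e_a$ of the form $\sqrt2\cos2\pi n_ax$ or $\sqrt2\sin2\pi n_ax$, with $n_a\ge1$, whose span contains the given test functions. Put $Z_a=\cN_{e_a}$, $\omega_a=2\pi vn_a$ and $\varsigma_a=2Kn_a$. Lemma~\ref{L-FF}, \eqref{rem} and their complex conjugates give
\begin{gather}\label{appeig}
\|(\mathsf H-\omega_a)Z_a\Omega\|_{-1}\to0 .
\end{gather}
The function $L\nabla Z_a\cdot\nabla Z_b=L^{-1}\sum_j(e_a'e_b')(x_j/L)$ is uniformly bounded, and so is $L\nabla Z_a\cdot\nabla\cS_\varphi$. By \eqref{SFbd}, \eqref{Gal} and $S^z\Omega=0$,
\begin{gather}\label{carre}
\bigl\|(L\nabla Z_a\cdot\nabla Z_b-\omega_a\varsigma_a\delta_{ab})\Omega\bigr\|\to0,\qquad
\bigl\|(L\nabla Z_a\cdot\nabla\cS_\varphi)\Omega\bigr\|\to0 .
\end{gather}

\subsection{Equal times}

Let $F=\exp(i\sum_a\lambda_aZ_a+i\cS_\varphi)$ with real $\lambda_a$ and $\varphi$. Pairing \eqref{appeig} with $F\Omega$ and using \eqref{GSR} and \eqref{carre}, we find
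\begin{gather*}
\omega_a\langle Z_aF\rangle=L\langle\nabla Z_a\cdot\nabla F\rangle+o(1)=i\omega_a\varsigma_a\lambda_a\langle F\rangle+o(1),
\end{gather*}
uniformly for bounded $\bar\lambda$. Thus $\partial_{\lambda_a}\langle F\rangle=-\varsigma_a\lambda_a\langle F\rangle+o(1)$. Integration gives \eqref{indep}. In particular, the distribution of $(Z_a)$ converges to the product $\nu$ of centered Gaussian measures with variances $\varsigma_a$.

\subsection{Time evolution}

Let $\mathcal L=\sum_a\omega_a(Z_a\partial_a-\varsigma_a\partial_a^2)$ on $L^2(\nu)$. This is the Hamiltonian of independent harmonic oscillators with frequencies $\omega_a$, written in the ground state representation. The space $C_c^\infty$ is a core for it. For $\Phi\in C_c^\infty$, equation \eqref{GSR} gives
\begin{gather*}
\mathsf H\,\Phi(Z)\Omega=\sum_a\partial_a\Phi(Z)\,\mathsf HZ_a\Omega-\sum_{a,b}\partial_a\partial_b\Phi(Z)\,(L\nabla Z_a\cdot\nabla Z_b)\Omega .
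\end{gather*}
By \eqref{appeig} and \eqref{carre}, this differs from $(\mathcal L\Phi)(Z)\Omega$ by $o(1)$ in the norm $\|\cdot\|_{-1}$. Hence
\begin{gather}\label{res}
\bigl\|(1+\mathsf H)^{-1}\bigl((1+\mathcal L)\Phi\bigr)(Z)\Omega-\Phi(Z)\Omega\bigr\|\to0 .
\end{gather}

For a sequence of states $\psi_L$ and $\Phi\in L^2(\nu)$, write $\psi_L\leadsto\Phi$ if
\begin{gather*}
\limsup\|\psi_L-\Phi'(Z)\Omega\|\le\|\Phi-\Phi'\|_{L^2(\nu)}
\end{gather*}
for every bounded continuous $\Phi'$. This convergence is linear and preserves scalar products. It is compatible with multiplication by bounded continuous functions of $Z$, and $\Omega\leadsto1$.

Since $(1+\mathcal L)C_c^\infty$ is dense, \eqref{res} shows that $\psi_L\leadsto\Phi$ implies $(1+\mathsf H)^{-1}\psi_L\leadsto(1+\mathcal L)^{-1}\Phi$. By the Stone--Weierstrass theorem the same holds for every continuous function of $\mathsf H$ vanishing at infinity, in particular for $e^{it\mathsf H}(1+\mathsf H)^{-1}$. The range of $(1+\mathcal L)^{-1}$ is dense, so $e^{it\mathsf H}\psi_L\leadsto e^{it\mathcal L}\Phi$.

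Applying this successively to the factors in \eqref{Weyl}, we see that the left-hand side converges to the corresponding vacuum expectation for the oscillators. Their two-point function is $\varsigma_a\delta_{ab}e^{-i\omega_a(t-t')}$, and Wick's theorem gives the right-hand side of \eqref{Weyl}. This completes the proof of Theorem~\ref{T-G}. \qed

\section{Conclusion}

We have proved the Luttinger liquid description of the charge density of the Gaudin--Yang gas at every repulsive coupling, with the parameters \eqref{vK}. In the scaling limit the dynamic structure factor consists of a single line, and spin excitations carry none of its weight.

Theorems~\ref{T-S} and~\ref{T-G} concern wavelengths and times proportional to $L$, while Theorem~\ref{T-L} is uniform down to microscopic wavelengths. We have not identified the limit of the spin density, which is expected to be an ${\rm SU}(2)$ current of level one. The spin current is not conserved, so low-lying states are not expected to exhaust the corresponding sum rule. Nor have we treated the critical exponents of the fermion field. These questions require a different argument.

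\end{document}
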